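\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\mf}{\mathfrak}\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mf g}\newcommand{\fa}{\mf a}\newcommand{\h}{\mf h}\newcommand{\fl}{\mf l}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\OO}{\mathbb O}
\newcommand{\oa}{{\bar 0}}\newcommand{\ob}{{\bar 1}}\newcommand{\la}{\lambda}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sQ}{\mathsf Q}
\newcommand{\Zhu}{\operatorname{Zhu}}\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\KL}{\mathrm{KL}}
\numberwithin{equation}{section}

\begin{document}
\title{Rationality of $W$-superalgebras at boundary admissible levels}
\author{Claude}
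\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie superalgebra with non-degenerate Killing form, and let $k$ be a boundary admissible level. We show that the associated variety of $L_k(\g)$ is the closure of an explicit nilpotent orbit. For $f$ in this orbit, we prove that the simple $W$-superalgebra $W_k(\g,f)$ is lisse and rational, in both the Neveu--Schwarz and the Ramond sectors. The main tool is an isomorphism, up to free fermions, between the quantum Hamiltonian reductions for $\g$ and for its even part.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Setup}
\subsubsection{Lie superalgebras and levels}
Let $\g$ be a simple complex Lie superalgebra with $\g_\ob\ne0$ and non-degenerate Killing form. We list these together with an integer $N$:
\[
\begin{array}{c|ccc}
\g&\mf{sl}(m|n),\ m\ne n&\mf{osp}(m|2n),\ m\ne 2n+2&F(4),\ G(3)\\ \hline
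N&m-n&2(m-2n-2)&6
\end{array}
\]
Write $\g_\oa=\fa\oplus\mf z$, where $\fa=\bigoplus_i\fa_i$ is a sum of simple ideals and $\mf z$ is the center. Then $\dim\mf z\le1$. Let $(\cdot|\cdot)$ be half the Killing form, so that $h^\vee=1$. We fix an integer $u>1$ prime to $N$ and put
\begin{equation}\label{level}
k=-1+1/u .
\end{equation}
In an arbitrary normalization this reads $k+h^\vee=h^\vee/u$. We refer to these levels as \emph{boundary admissible}; cf.\ \cite{GK,KW17}. Let $L=L_k(\g)$ be the simple quotient of the affine vertex superalgebra $V^k(\g)$.

The set $\{y\in\fa_i\mid(\ad y)^{2u}=0\}$ is the closure of a nilpotent orbit $\OO_i$ \cite{Ar15a}. We put $\OO=\prod_i\OO_i$.

\subsubsection{Rational $W$-algebras}
For a nilpotent $f\in\fa$, Kac, Roan and Wakimoto \cite{KRW} defined a reduction functor $H_\g$ and the $W$-superalgebra $W^k(\g,f)=H_\g(V^k(\g))$. Its simple quotient is $W_k(\g,f)$. We always use the Dynkin grading.

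Let $V$ be a vertex superalgebra with weights in $\frac12\Z$, and let $\theta$ act by $e^{2\pi i\Delta}$ in weight $\Delta$. Untwisted supermodules form the \emph{Neveu--Schwarz sector}, and $\theta$-twisted ones form the \emph{Ramond sector}. A module has \emph{positive energy} if it admits a compatible grading by $\frac12\Z_{\ge0}$. We call $V$ \emph{rational} if all positive energy modules in both sectors are semisimple. It is \emph{lisse} if $R_V=V/C_2(V)$ is finite dimensional. The \emph{associated variety} $X_V$ is the reduced spectrum of $R_V$.

For Lie algebras, the rationality of the exceptional $W$-algebras was conjectured by Kac and Wakimoto \cite{KW08} and, in extended form, by Arakawa \cite{Ar15a}. It was proved in \cite{Ar15b,AvE,McR}. For Lie superalgebras, the results known to us concern particular families. They include the $N=1$ and $N=2$ minimal models \cite{Ad97,Ad01}, and principal $W$-superalgebras of $\mf{sl}(n|1)$, $\mf{osp}(2|2n)$ and $\mf{osp}(1|2n)$ \cite{CGN,CL1,CL2}. The family $\mf{sl}(n+1|n)$ is related to Kazama--Suzuki cosets; see \cite{CKLSS}. Beyond the minimal models, these results rest on dualities and coset realizations specific to each family.

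\subsubsection{Whittaker categories}
Chen and Cheng \cite{CC} study finite $W$-superalgebras by restricting Whittaker modules to $\g_\oa$. They use Kostant's theorem on tensor products to obtain blocks, indexed by central characters of an even subalgebra modulo the root lattice. They use Harish-Chandra bimodules to import information from category $\mc O$.

Two things are missing in the affine case. The $W$-algebra of $\g_\oa$ does not come with a map to $W^k(\g,f)$, and there is no center acting on the modules.

\subsubsection{Goals}
Our goal is to carry the method of \cite{CC} over to affine $W$-superalgebras, and so to settle the rationality problem at the levels \eqref{level}, uniformly in $\g$. We do not treat other levels, or superalgebras with zero Killing form.

\subsection{Main results}
\subsubsection{Restriction to the even part}
The first result removes the first obstacle. Let $H=H_\fa$ be the reduction with respect to $\fa$ and the same element $f$.

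\begin{thmA}
Let $f\in\fa$ be nilpotent, and let $M$ be a non-negatively graded smooth $\widehat\g$-module of any level, semisimple over a Cartan subalgebra. There are algebras of free fermions $\mc F$ and $\Phi_\ob$, depending only on $(\g,f)$, and a natural weight-preserving isomorphism
\[
H^\bullet_\g(M)\otimes\mc F\cong H^\bullet(M)\otimes\Phi_\ob .
\]
If $M$ is a quotient of $V^k(\g)$, this is an isomorphism of vertex superalgebras.
\end{thmA}

A finite-dimensional analogue is due to Shu and Xiao \cite{SX}. One step of our proof is a version of the translation theorem of Arakawa, Creutzig and Feigin \cite{ACF}.

\subsubsection{Associated varieties}
\begin{thmB}
At the level \eqref{level} we have $X_L=\overline\OO$. In particular, $L$ is quasi-lisse.
\end{thmB}

\subsubsection{Rationality}
\begin{thmC}
Let $k$ be as in \eqref{level} and let $f\in\OO$. Then $H_\g(L)=W_k(\g,f)$, and this vertex superalgebra is lisse and rational.
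\end{thmC}

The orbit $\OO$ is principal as soon as $u$ is at least the Coxeter number of each $\fa_i$. Thus the principal $W$-superalgebra of every $\g$ in our list is lisse and rational at infinitely many levels. For $\mf{sl}(m|n)$ with the supertrace form, these levels are
\[
k=-(m-n)+\frac{m-n}{u},\qquad u\ge\max(m,n),\quad\gcd(u,m-n)=1 .
\]
The case $\mf{sl}(2|1)$ gives the unitary $N=2$ minimal models.

Along the way we describe the highest weight $L$-modules. Such modules have been studied by Gorelik and Kac \cite{GK}, Gorelik and Serganova \cite{GS}, and Li and Wang \cite{LW}. The use of odd reflections and Enright functors comes from \cite{GK,GS}. We do not claim that Propositions \ref{evensub} and \ref{catO} are new. We prove them because we need all Borel subalgebras and non-semisimple Cartan actions.

\subsection{Structure of the paper}
Section \ref{s2} states the results we quote. Theorem A is proved in Section \ref{s3}. Section \ref{s4} treats category $\mc O$ for $L$. In Section \ref{s5} we compute Zhu algebras and prove Theorem B. The block decomposition and Theorem C are in Section \ref{s6}. Appendix \ref{app} supplies an auxiliary simplicity statement for the even part.

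\section{Preliminaries}\label{s2}

\subsection{Quantum Hamiltonian reduction}
Fix a Cartan subalgebra $\h$, with root system $\Delta$ and root lattice $Q$. Let $\{e,2x,f\}$ be an $\mf{sl}_2$-triple in $\fa$ with $x\in\h$, and let $\g=\bigoplus_j\g_j$ be the grading by $\ad x$. Choose a homogeneous basis $e_\alpha\in\g_{j_\alpha}$ of $\mf n=\g_{>0}$.

The complex of \cite{KRW} is $C_\g(M)=M\otimes\Lambda\otimes\Phi$. Here $\Lambda$ is generated by ghosts $\varphi_\alpha,\varphi^\alpha$ of parity opposite to $e_\alpha$. The algebra $\Phi=\Phi_\oa\otimes\Phi_\ob$ is generated by neutral fields $\Phi_\alpha$, for $j_\alpha=\frac12$, of the same parity as $e_\alpha$. The differential $\mathsf d$ is the zero mode of
\[
\sQ=\sum_\alpha\pm\bigl(e_\alpha+\Phi_\alpha+(f|e_\alpha)\bigr)\varphi^\alpha-\tfrac12\sum_{\alpha,\beta,\gamma}\pm c_{\alpha\beta}^\gamma\,\varphi_\gamma\varphi^\alpha\varphi^\beta ,
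\]
where $\Phi_\alpha=0$ for $j_\alpha\neq\frac12$. The signs are those of \cite{KRW} and will play no role. Besides the ghost number we use the following gradings:
\[
\begin{array}{c|cccc}
&y\in\g_j&\varphi_\alpha&\varphi^\alpha&\Phi_\alpha\\ \hline
\text{degree}&1&1&0&1/2\\
\text{charge}&j&j_\alpha&-j_\alpha&0
\end{array}
\]
The \emph{weight} is the degree minus the charge. The differential preserves the weight and does not raise the degree. We write $H_\g$ and $H$ for the zeroth cohomology.

\begin{itemize}
\item[(R1)] \cite{KW04,DSK}. Let $C_-\subset C_\g(V^k(\g))$ be generated by the $\varphi^\alpha$, the $\Phi_\alpha$, and the ghost-corrected currents of $\g_{\le0}$. It is a subcomplex with charges $\le0$, ghost numbers $\ge0$ and finite-dimensional weight spaces. Its cohomology is $W^k(\g,f)$, concentrated in ghost number $0$. This algebra is freely generated by lifts of a basis of $\g^f$, where $\g^f\cap\g_{-j}$ has weight $1+j$.

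The same argument applies to the Weyl $\widehat\fa$-module $V(E)$ induced from a finite-dimensional $\fa$-module $E$. It shows that $H(V(E))$ has a PBW basis in the generators for $\fa^f$, applied to a lift of $E$.
\item[(R2)] \cite{Ar15a}. Let $\KL$ be the category of graded $\widehat\fa$-modules on which $\fa[t]$ acts locally finitely and $t\fa[t]$ acts locally nilpotently. Then $H^i$ vanishes on $\KL$ for $i\ne0$, so $H$ is exact. (The proof, written for simple $\fa$, applies to semisimple $\fa$.)
\end{itemize}

\subsection{Admissible levels for the even part}
Let $\Z_{(u)}$ be the ring of rational numbers with denominator prime to $u$. For an even root $\alpha$ put $n_\alpha=2/(\alpha|\alpha)$. The possible values are:
\begin{itemize}
\item $\pm(m-n)$ for $\mf{sl}(m|n)$;
\item $r,\,2r,\,-r/2$ with $r=m-2n-2$ for $\mf{osp}(m|2n)$;
\item $3,6,-2$ for $F(4)$, and $2,6,-3/2$ for $G(3)$.
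\end{itemize}
So each $n_\alpha$ is a unit of $\Z_{(u)}$. By inspection, $(Q|Q)\subset\Z_{(u)}$ and $u$ is prime to the lacing number of each $\fa_i$. Also, $u$ is odd unless $\g=\mf{sl}(m|n)$.

Let $\theta_i$ be the highest root of $\fa_i$, let $n_i=n_{\theta_i}$, and let $h_i^\vee$ be the dual Coxeter number of $\fa_i$. Comparing Killing forms gives
\begin{equation}\label{index}
h_i^\vee=n_i+I_i,\qquad I_i>0,
\end{equation}
where $2I_i$ is the index of the $\fa_i$-module $\g_\ob$. The level of $\fa_i$ in $L$, in the usual normalization, is $k_i=kn_i$. Hence
\[
k_i+h_i^\vee=p_i/u,\qquad p_i=n_i+uI_i=h_i^\vee+(u-1)I_i .
\]
The number $p_i$ is an integer, prime to $u$, and at least $h_i^\vee$. Thus $k_i$ is principal admissible with denominator $u$. We use the following facts.

\begin{itemize}
\item[(A1)] \cite{KW88}. The maximal ideal of $V^{k_i}(\fa_i)$ is generated by a singular vector of weight $s_\alpha\cdot k_i\Lambda_0$, where $\alpha=u\delta-\theta_i$.
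\item[(A2)] \cite{Ar16}. Let $\la$ be the highest weight of an $L_{k_i}(\fa_i)$-module. For every root $\alpha$ of $\fa_i$, the integers $n$ with $\la((\alpha+n\delta)^\vee)\in\Z$ form one class modulo $u$. If $\gamma$ is a simple root with $\la(\gamma^\vee)\in\Z$, then $\la(\gamma^\vee)\ge0$. The $L_{k_i}(\fa_i)$-modules in $\KL$ are semisimple.
\item[(A3)] \cite{Ar15a,McR}. The associated variety of $L_{k_i}(\fa_i)$ is $\overline\OO_i$. For $f\in\OO_i$, the algebra $H(L_{k_i}(\fa_i))$ is non-zero and lisse, and its simple quotient is rational. (The Ramond sector is covered because the subalgebra of integral weights is strongly rational.)
\end{itemize}
By conjugation, (A2) holds for the Borel subalgebra attached to any alcove of $\fa_i$. By Proposition \ref{simple} in the appendix, $H(L_{k_i}(\fa_i))$ is already simple.

\subsection{Zhu algebras and Harish-Chandra bimodules}\label{s23}
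Fix a sector. Call $a\in V$ of weight $\Delta$ \emph{integral} if it has a weight-preserving mode in this sector. In the Ramond sector this always holds, and in the Neveu--Schwarz sector it means $\Delta\in\Z$. For a $V$-module $Y$, let $\Zhu(Y)$ be the quotient of $Y$ by the vectors
\[
\operatorname{Res}_z Y(a,z)y\,\frac{(1+z)^{\Delta}}{z^2}\quad(a\text{ integral}),\qquad
\operatorname{Res}_z Y(a,z)y\,\frac{(1+z)^{\Delta-1/2}}{z}\quad(\text{otherwise}).
\]
Then $\Zhu(V)$ is an algebra and $\Zhu(Y)$ is a bimodule over it. The algebra $\Zhu(V)$ acts on the \emph{singular vectors} of a module, that is, on the vectors killed by all weight-lowering modes. Each $\Zhu(V)$-module is the top of an induced module. See \cite{FZ,DLM98,DSK}.

Let $\mf k$ be a reductive Lie algebra containing our $\mf{sl}_2$-triple. We need three facts about Harish-Chandra $U(\mf k)$-bimodules. Write $\chi_\la$ for the central character of highest weight $\la$.
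\begin{itemize}
\item[(H1)] \cite{Ko}. Let $E$ be finite dimensional. If a subquotient of $E\otimes U(\mf k)$ has right central character $\chi_\la$, then its left central characters are among the $\chi_{\la+\eta}$, with $\eta$ a weight of $E$.
\item[(H2)] \cite{BG,So}. A finitely generated Harish-Chandra bimodule $X$ embeds into $\prod_P\operatorname{Hom}_\C(P,X\otimes_{U(\mf k)}P)$. Here $P$ runs over the finitely generated modules that are locally finite over a fixed Borel subalgebra.
\item[(H3)] \cite{Gi,Lo}. The finite reduction $X\mapsto X_\dagger$ at $f$ is exact and monoidal. It vanishes on $X$ unless $f$ lies in the associated variety of $X$. Suppose that $\dim X_\dagger<\infty$. Then every sub-bimodule of $X_\dagger$ that is stable under the centralizer of the triple has the form $X'_\dagger$, for a sub-bimodule $X'\subset X$.
\end{itemize}

\section{Restriction to the even part}\label{s3}

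In this section $k$ and $f$ are arbitrary. We shall deform differentials, using the following observation twice.

\begin{lem}\label{isotopy}
Let $\mathsf d_t$ be a $\C[t]$-linear differential on $B[t]$. Let $\nabla=\partial_t+\Xi$, with $\Xi$ even and $\C[t]$-linear, be locally nilpotent and commute with $\mathsf d_t$. Then $(B,\mathsf d_0)\cong(B,\mathsf d_1)$. If $B$ is a vertex superalgebra and $\Xi$ is a derivation, this is an isomorphism of vertex superalgebras.
\end{lem}
\begin{proof}
For $c\in\C$, evaluation at $t=c$ maps $\ker\nabla$ bijectively onto $B$. The inverse is $b\mapsto\sum_i(c-t)^i\nabla^ib/i!$. The kernel is a subcomplex, and it is a subalgebra in the second case.
\end{proof}

A \emph{$bc$-system} is generated by finitely many dual pairs of odd fields $b_i,c^i$. We give them degrees $1,0$ and opposite charges. Its weight spaces are finite dimensional, and its weights are bounded below.

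\subsection{Translation}
The next lemma and the family $\sQ_t$ in its proof follow \cite{ACF}.

\begin{lem}\label{transl}
Let $\mc F$ be a $bc$-system. Let $\varrho(e_\alpha)\in\mc F$ have degree $1$ and charge $j_\alpha$, and suppose that these fields represent $\mf n[t^{\pm1}]$ at level zero. Define $\mathsf d'$ on $C_\g(M)\otimes\mc F$ by replacing $e_\alpha$ with $e_\alpha+\varrho(e_\alpha)$ in $\sQ$. Then there is a natural isomorphism
\[
\Theta:(C_\g(M)\otimes\mc F,\mathsf d\otimes1)\to(C_\g(M)\otimes\mc F,\mathsf d').
\]
It preserves weights and vertex algebra structures, and $\Theta-1$ raises the charge of the factor $\mc F$. The same holds with $\fa$ in place of $\g$.
\end{lem}
\begin{proof}
Put $\sQ_t=\sQ+\sum\pm t^{2j_\alpha}\varrho(e_\alpha)\varphi^\alpha$, with zero mode $\mathsf d_t$. Rescaling $e_\alpha$ by $t^{2j_\alpha}$ is an automorphism of $\mf n$, so $\sQ_t$ has regular operator product with itself. The product of $\sQ_t$ with $\dot\sQ_t=\partial_t\sQ_t$ has at most a simple pole, as there are no double contractions. Differentiating in $t$ and using skew-symmetry, we obtain $\mathsf d_t\dot\sQ_t=0$.

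Define the \emph{height} as twice the $\mc F$-charge minus the exponent of $t$. Then $\mathsf d_t$ preserves the height. The element $\dot\sQ_t$ lies in the subcomplex $C_-\otimes\mc F[t]$, and it has weight, height and ghost number equal to $1$. The part of this subcomplex of given weight and height is finite dimensional. Filtering it by the $\mc F$-charge and using (R1), we see that it has no cohomology in ghost number $1$. Hence $\dot\sQ_t=\mathsf d_t\eta$ for an even $\eta\in C_-\otimes\mc F[t]$ of weight $1$ and height $1$.

The operator $\nabla=\partial_t+\eta_{(0)}$ commutes with $\mathsf d_t$, preserves the weight, and raises the height by $1$. Let $v\in C_\g(M)$. On the $C_-$-module $C_-v$ the charge is bounded above, so the weight is bounded below. On each weight space of $C_-v\otimes\mc F[t]$, the $\mc F$-weight is therefore bounded above, and hence so is the height. Thus $\nabla$ is locally nilpotent, and Lemma \ref{isotopy} gives $\Theta$.

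The term $(-t)^i\nabla^ib/i!$ has the height of $b$ and is divisible by $t^i$. This gives the assertion about $\Theta-1$.
\end{proof}

\subsection{Proof of Theorem A}
Let $\mc F$ be the $bc$-system with generators $b_\alpha,c^\alpha$ of charges $j_\alpha,-j_\alpha$, where $e_\alpha$ runs over the odd basis vectors of $\mf n$.

The algebra $\operatorname{Hom}_{U(\mf n_\oa)}(U(\mf n),\C)$ is an exterior algebra on generators $c^\alpha$. The element $e_\alpha$ acts on it by a derivation $\sum_\gamma P_\alpha^\gamma(c)\,\partial/\partial c^\gamma$. Here $P_\alpha^\gamma(0)=\pm\delta_{\alpha\gamma}$ for odd $e_\alpha$, and $P^\gamma_\alpha(0)=0$ for even $e_\alpha$. Put $\varrho(e_\alpha)=\sum_\gamma P_\alpha^\gamma(c)\,b_\gamma$.

Any anomaly in the operator products of these fields would be a differential polynomial in the $c^\alpha$ of positive charge, and is therefore zero. By Lemma \ref{transl}, the cohomology of $\mathsf d'$ is $H_\g^\bullet(M)\otimes\mc F$.

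We now deform $\mathsf d'$. Fix an integer $R>2\max j_\alpha$. For odd $e_\alpha$ put $w_\alpha=R-2j_\alpha$. Define a grading operator $w$ which equals $w_\alpha$ on $c^\alpha,\varphi^\alpha$ and $-w_\alpha$ on $b_\alpha,\varphi_\alpha$, and which is zero on all other generators. The terms of the element defining $\mathsf d'$ have the following values of $w$.
\begin{itemize}
\item Terms with only even indices, other than those coming from $\varrho$, have $w=0$.
\item For odd $e_\alpha$, the term $(e_\alpha+\Phi_\alpha)\varphi^\alpha$ has $w>0$.
\item A cubic ghost term with $e_\alpha,e_\beta$ odd has $w>0$. If $e_\alpha$ is even and $e_\beta,e_\gamma$ are odd, it has $w=2j_\alpha>0$.
\item A term $c^{\beta_1}\cdots c^{\beta_s}b_\gamma\varphi^\alpha$ has $w=sR$ if $e_\alpha$ is odd. If $e_\alpha$ is even, then $s\ge1$ and $w=(s-1)R+2j_\alpha$.
\end{itemize}
Consequently $D_t=t^w\mathsf d't^{-w}$ is polynomial in $t$. We have $D_1=\mathsf d'$ and $D_0=\mathsf d_\fa+\mathsf d_K$. Here $\mathsf d_\fa$ is the differential for $\fa$, and $\mathsf d_K$ is the zero mode of $\sum\pm b_\alpha\varphi^\alpha$, summed over odd indices.

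The differential $\mathsf d_K$ sends $c^\alpha\mapsto\pm\varphi^\alpha$ and $\varphi_\alpha\mapsto\pm b_\alpha$. On the algebra generated by these four families it is a Koszul differential with cohomology $\C$. So the cohomology of $D_0$ is $H^\bullet(M)\otimes\Phi_\ob$.

Let $\xi$ be the zero mode of $\sum\pm w_\alpha\varphi_\alpha c^\alpha$, with signs chosen so that $[D_0,\xi]=w$. Put
\[
\nabla=\partial_t+t^{-1}[D_t-D_0,\xi]=\partial_t+t^{-1}\bigl([D_t,\xi]-w\bigr).
\]
Since $D_t^2=0$ and $t\,\partial_tD_t=[w,D_t]$, we have $[\nabla,D_t]=0$. The operator $\nabla$ preserves the weight and the ghost number, and does not raise the degree. It raises $w$ minus the exponent of $t$ by one.

Consider vectors of bounded degree and fixed ghost number. They involve boundedly many modes of the $\varphi_\alpha$, and hence boundedly many modes of the $\varphi^\alpha$. They also involve boundedly many modes of the fermions $c^\alpha$. So $w$ is bounded above on such vectors, and $\nabla$ is locally nilpotent. Lemma \ref{isotopy} completes the proof. \qed

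\medskip
By Theorem A and (R2), $H_\g$ is exact on the subquotients of $V^k(\g)$. In particular, $H_\g(L)$ is a quotient of $W^k(\g,f)$.

\section{Blocks and simple objects in category $\mc O$}\label{s4}

From now on $k$ is given by \eqref{level}. The derivation $d\in\widehat\h$ acts on all modules as $-L_0$, where $L_0$ is the Sugawara operator.

\subsection{Alcoves}
Regard the real roots $\alpha+n\delta$ as affine functions on $\operatorname{Hom}(Q,\mathbb R)\subset\h$. Their zero sets cut this space into alcoves. An alcove $\sA$ determines a Borel subalgebra of $\widehat\g$, whose real roots are those positive on $\sA$. The simple roots correspond to the walls of $\sA$.

The Weyl vector $\rho_\sA$ has level $1$ and satisfies $2(\rho_\sA|\gamma)=(\gamma|\gamma)$ for simple $\gamma$. If $\sB$ lies across the wall of $\gamma$, then $\rho_\sB=\rho_\sA+\gamma$ for isotropic $\gamma$, and $\rho_\sB=\rho_\sA-\gamma$ otherwise. All $\rho_\sA$ have the same norm, and $(\rho_\sA|\gamma)\in\Z_{(u)}$ for every real root $\gamma$.

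Let $L_\sA(\nu)$ be the simple module of highest weight $\nu-\rho_\sA$ and level $k$. The condition $d=-L_0$ means that $(\nu|\nu)=(\rho_\sA|\rho_\sA)$. Let $\mc O_\sA$ be the category of finitely generated modules of level $k$ that are locally finite over the Borel subalgebra of $\sA$. We do not require $\widehat\h$ to act semisimply.

\begin{lem}\label{wall}
Let $\sB$ lie across the wall of a simple root $\gamma$ of $\sA$.
\begin{enumerate}
\item Let $\gamma$ be isotropic. Then $L_\sA(\nu)=L_\sB(\nu)$ if $(\nu|\gamma)\ne0$, and $L_\sA(\nu)=L_\sB(\nu+\gamma)$ otherwise.
\item Let $\alpha\in\{\gamma,2\gamma\}$ be an even root. Consider modules on which $e_\alpha$ is locally nilpotent and $\alpha^\vee$ is locally finite with no integer eigenvalues. On such modules the functor $TM=M[e_{-\alpha}^{-1}]/M$ is exact, it takes $L$-modules to $L$-modules, and $TL_\sA(\nu)\cong L_\sB(\nu)$.
\end{enumerate}
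Part (2), with $\widehat\fa_i$ in place of $\widehat\g$, holds as well.
\end{lem}
\begin{proof}
Part (1) is the rule for odd reflections. For (2), write $y=e_{-\alpha}$. It acts injectively on $M$, so $T$ is exact. The fields of the maximal ideal of $V^k(\g)$ span a space on which $\ad y$ acts locally nilpotently. So if they vanish on $M$, they vanish on $M[y^{-1}]$.

Let $M=L_\sA(\nu)$. It is a direct sum of simple Verma modules for the $\mf{sl}_2$ of $\alpha$, and $TM$ is a direct sum of simple lowest weight modules. A submodule $M'\supsetneq M$ of $M[y^{-1}]$ therefore contains $y^{-j}v$ for all $j$, for some $0\ne v\in M$. The set of all $v\in M$ with this property is a $\widehat\g$-submodule, so it is $M$. Hence $M'=M[y^{-1}]$, and $TM$ is simple. Its highest weight for $\sB$ is $\nu-\rho_\sA+\gamma=\nu-\rho_\sB$, as one sees in the rank one subalgebra of $\gamma$.
\end{proof}

\subsection{Integral root systems}
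For a weight $\la$ of level $k$, put
\[
\Sigma(\la)=\{\gamma\text{ a real root}\mid(\la|\gamma)\in\Z_{(u)}\}.
\]
This set does not change if we add $\rho_\sA$, a root, or a multiple of $\delta$ to $\la$. It contains $\alpha+n\delta$ for at most one class of $n$ modulo $u$. It contains every even root $\alpha$ with $\la(\alpha^\vee)\in\Z$, and every $\gamma$ with $(\la+\rho_\sA|\gamma)=0$.

Let $\Sigma=\Sigma(\nu)$. By a \emph{chamber} we mean a component of the complement of the even hyperplanes of $\Sigma$. Let $\sA,\sB$ lie in the same chamber, and join them by a generic segment. Applying Lemma \ref{wall} at each wall crossed, we \emph{transport} $L_\sA(\nu)$ to a simple module $L_\sB(\nu_\sB)$. The parameter $\nu$ changes only at isotropic walls belonging to $\Sigma$.

Call $\Sigma$ \emph{dilated} if
\[
\Sigma=\{\alpha+(un+\beta(\alpha))\delta\mid\alpha\in\Delta,\ n\in\Z\}\quad\text{for some }\beta\in\operatorname{Hom}(Q,\Z).
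\]
There are finitely many dilated systems. Each is the system of real roots of a subalgebra $\widehat\g^\Sigma\cong\widehat\g$ with minimal imaginary root $u\delta$. An alcove $\sA$ determines a Borel subalgebra of $\widehat\g^\Sigma$, with a Weyl vector $\rho^\Sigma_\sA$.

Let $L^\Sigma_\sA(\nu)$ be the simple $\widehat\g^\Sigma$-module of highest weight $\nu-\rho_\sA^\Sigma$. Since $(\nu|u\delta)=1=(\rho^\Sigma_\sA|u\delta)$, \emph{this module has level zero}.

\begin{lem}\label{compare}
Let $\Sigma=\Sigma(\nu)$ be dilated. Let $\alpha\in\Sigma$ be a positive even root bounding the chamber of $\sA$. Let $\sB$ be an alcove in this chamber having the hyperplane of $\alpha$ as a wall. Then $L_\sB(\nu_\sB)$ is integrable for the $\mf{sl}_2$ of $\alpha$ if and only if $L_\sA^\Sigma(\nu)$ is.
\end{lem}
\begin{proof}
The only walls of $\Sigma$ crossed by the transport are isotropic. At these walls Lemma \ref{wall}(1) applies to both algebras, so $L^\Sigma_\sA(\nu)=L^\Sigma_\sB(\nu_\sB)$. If $\alpha/2$ is a root, then $u$ is odd and $\alpha/2\in\Sigma$. Thus the same root, $\alpha$ or $\alpha/2$, is simple at $\sB$ for both algebras, and $\rho_\sB(\alpha^\vee)=\rho_\sB^\Sigma(\alpha^\vee)$. For both modules, integrability means that $(\nu_\sB-\rho_\sB)(\alpha^\vee)\in\Z_{\ge0}$.
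\end{proof}

\begin{prop}\label{evensub}
The currents of $\fa$ generate $L_\fa:=\bigotimes_iL_{k_i}(\fa_i)$ inside $L$.
\end{prop}
\begin{proof}
Let $\sA$ have $0$ as a vertex, and write $L=L_\sA(\nu)$. Then $\Sigma=\{\alpha+un\delta\}$ and $\nu\equiv\rho^\Sigma_\sA$ modulo $\C\delta$. So $L^\Sigma_\sA(\nu)$ is one dimensional.

Suppose that the subalgebra generated by $\fa_i$ is not simple. By (A1), $L$ has a simple $\widehat\fa_i$-subquotient whose highest weight, shifted by the Weyl vector of $\widehat\fa_i$, is negative on $\alpha^\vee$. Here $\alpha=u\delta-\theta_i$, a root bounding the chamber of $\sA$.

Transport $L$ to an alcove $\sB$ as in Lemma \ref{compare}. An isotropic wall leaves the module unchanged. At a wall of $\widehat\fa_j$ with $j\ne i$, the functor $T$ changes only multiplicity spaces of $\widehat\fa_i$-modules. At a wall of $\widehat\fa_i$, it preserves the shifted highest weight of our subquotient, by Lemma \ref{wall}(2). So $L_\sB(\nu_\sB)$ has an $\widehat\fa_i$-subquotient that is not integrable for $\alpha$. This contradicts Lemma \ref{compare}.
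\end{proof}

For dilated $\Sigma$, let $S_\sA(\Sigma)=L_\sA(\nu)$, where $\nu$ is the unique element of $\rho_\sA^\Sigma+\C\delta$ having the norm of $\rho_\sA$.

\begin{prop}\label{catO}
If $L_\sA(\nu)$ is an $L$-module, then $\Sigma=\Sigma(\nu)$ is dilated and $L_\sA(\nu)=S_\sA(\Sigma)$. Every $L$-module in $\mc O_\sA$ is semisimple.
\end{prop}
\begin{proof}
By Proposition \ref{evensub} and (A2), the even roots of $\Sigma$ are exactly the integral ones, and they lie over all even roots of $\g$. The transports of $L_\sA(\nu)$ are $L$-modules. So, for $\alpha$ and $\sB$ as in Lemma \ref{compare}, (A2) gives
\begin{equation}\label{ineq}
(\nu_\sB-\rho_\sB)(\alpha^\vee)\in\Z_{\ge0}.
\end{equation}

Suppose that $\Sigma$ has no odd root. Then $\nu_\sB=\nu$ and $\rho_\sB(\alpha^\vee)=1$. Hence $\nu(\alpha^\vee)\ge1$ for every wall $\alpha$ of the chamber. Sum these inequalities over the walls belonging to $\widehat\fa_i$, with the dual marks as coefficients. This gives $n_i\ge h_i^\vee$, contrary to \eqref{index}.

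So $\Sigma$ has an odd root. The even roots and any one odd root generate $Q$. Therefore $\alpha\mapsto(\nu|\alpha)$ maps $Q$ to $u^{-1}\Z_{(u)}$, and $\Sigma$ is dilated. By \eqref{ineq} and Lemma \ref{compare}, the level zero module $L^\Sigma_\sA(\nu)$ is integrable for the copy of $\widehat\fa$ in $\widehat\g^\Sigma$. Its loop algebra then acts trivially. As $\g$ is simple, $L^\Sigma_\sA(\nu)$ is one dimensional. This proves the first claim.

Let $M\in\mc O_\sA$ be an $L$-module. We may assume that its weights lie in one coset of $Q+\C\delta$. This coset determines $\Sigma$, so every composition factor of $M$ is $S_\sA(\Sigma)$. Thus $M$ has finite length and is generated by its highest generalized weight space. It suffices to show that $\h$ acts semisimply.

For $h\in\h$, the nilpotent part $h^{\rm nil}$ of its action is an endomorphism of $M$. It is linear in $h$ and compatible with the functors $T$, which are faithful here. Consider the alcove of $\Sigma$ containing $\sA$, and let $\gamma$ be one of its simple roots. Transport $M$, inside this alcove, to some $\sB$ for which $\gamma$ is simple. The new highest weight $\la$ satisfies $(\la|\gamma)=(\rho^\Sigma_\sB-\rho_\sB|\gamma)=0$. So $\la-\gamma$ is not a weight, and $[e_\gamma,e_{-\gamma}]$ kills the highest generalized weight space. Hence $h^{\rm nil}=0$ for the $\h$-component $h$ of $[e_\gamma,e_{-\gamma}]$. These components span $\h$.
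\end{proof}

\subsection{Lowest weights}
For $p\in\operatorname{Hom}(Q,\mathbb R)$, choose $d_p\in\widehat\h$ such that $\gamma(d_p)=\gamma(p)$ for all real roots $\gamma$. Let $W_p$ be the group generated by the reflections in the even roots vanishing at $p$.

\begin{lem}\label{energy}
Let $p\in\overline\sA$, and let $\la$ be the highest weight of $S_\sA(\Sigma)$. Then $\la(d_p)$ depends only on the $W_p$-orbit of $\Sigma$.
\end{lem}
\begin{proof}
Cross a wall $\gamma$ through $p$. Each of $\rho_\sA$ and $\rho^\Sigma_\sA$ changes by a multiple of $\gamma$, and its norm is preserved. So $\la$ changes by a multiple of $\gamma$, and $\la(d_p)$ does not depend on the alcove around $p$. An element $w\in W_p$ fixes $d_p$ and takes $\la$ to the highest weight of $S_{w\sA}(w\Sigma)$.
\end{proof}

\subsection{The center of $\g_\oa$}
\begin{lem}\label{lattice}
If $\mf z\ne0$, its Heisenberg algebra lies in a rank one lattice vertex algebra $\mc V\subset L$. The lattice is positive definite, and $\mc V$ commutes with $\widehat\fa$.
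\end{lem}
\begin{proof}
Let $0\ne\omega\in\mf z$ take integer values on roots. Its current has non-zero level. The spectral flows $\sigma^jL$ along $\omega$ are simple $L$-modules. They are highest weight modules for translates of an alcove $\sA$, and these translates differ from $\sA$ only by isotropic reflections. By Proposition \ref{catO}, the $\sigma^jL$ fall into finitely many isomorphism classes. So $\sigma^{\pm j}L\cong L$ for some $j>0$.

Let $L^c$ be the conformal vector of the commutant of the Heisenberg algebra. Spectral flow does not change it. The images of the vacuum under the two isomorphisms therefore lie in $\mc V=\ker L^c_{-1}$, and they have non-zero opposite $\omega$-charges. The algebra $\mc V$ commutes with $\widehat\fa$ and is a multiplicity-free sum of Fock modules. Since $L$ is simple, $Y(a,z)b\neq0$ for all non-zero $a,b$. Hence $\mc V$ is a lattice vertex algebra \cite{LX}. The lattice is positive definite because $L$ is non-negatively graded.
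\end{proof}

So $\omega$ is nilpotent in $R_{\mc V}$, and $\omega_{(0)}$ acts semisimply on every $\mc V$-module \cite{DLM97}. If $\mf z=0$, we put $\mc V=\C$.

\section{Zhu algebras}\label{s5}

From now on $f\in\OO$. Put
\[
\mc B=H(L),\qquad\mc W=H(L_\fa).
\]
By Proposition \ref{evensub}, Lemma \ref{lattice} and (R2), $\mc B$ contains commuting copies of $\mc W$ and $\mc V$. By (A3), $\mc W$ is non-zero, lisse and rational.

\begin{lem}\label{pbw}
The algebra $H(V^k(\g))$ is freely generated by the generators of the $W$-algebra of $\fa$ and lifts of a basis of $\mf m=\mf z\oplus\g_\ob$. The algebra $\mc B$ is lisse, and its weights are bounded below.
\end{lem}
\begin{proof}
Filter $V^k(\g)$ by the number of factors from $\mf m$. This filtration is $\widehat\fa$-stable, and the associated graded algebra is the affine vertex algebra of $\fa\ltimes\mf m$, with $\mf m$ abelian. The argument of (R1) shows that its reduction is freely generated by $\fa^f\oplus\mf m$. The first claim follows from (R2).

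Only odd generators can have weight $\le0$, so the weights are bounded below. In $R_{\mc B}$, the odd generators square to zero. The even ones are nilpotent, since $\mc W$ and $\mc V$ are lisse.
\end{proof}

\subsection{The Zhu algebra of $L$}
Fix a sector, and grade $L$ by weight, so that $y\in\g_j$ has weight $1-j$. Put $p=x$ in the Neveu--Schwarz sector and $p=0$ in the Ramond sector. In the latter case, spectral flow by $x$ identifies twisted $L$-modules with untwisted ones. In both cases the energy operator is $-d_p$, up to a constant.

Let $\fl$ be spanned by $\h$ and the root spaces of the real roots vanishing at $p$, with the central element specialized to $k$. Then $\fl$ is isomorphic to $\bigoplus_{j\in\Z}\g_j$ or to $\g$, respectively, and it contains our triple. Write $\fl_\oa=\fl_\fa\oplus\mf z$. The Weyl group of $\fl_\oa$ is $W_p$.

We have $\Zhu(V^k(\g))=U(\fl)$. Its quotient $\mc A=\Zhu(L)$ is a Harish-Chandra bimodule over $\fl_\oa$. Let $\Omega\in\mc A$ be the image of the conformal vector defining the weight.

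Let $\chi_\la$ be a central character of $\fl_\oa$. The dot action and the linear action of $W_p$ agree modulo roots. So the $W_p$-orbit of $\Sigma(\la)$ depends only on $\chi_\la$. We call it the \emph{class} of $\chi_\la$. By construction,
\begin{equation}\label{class}
\chi_\la\text{ and }\chi_{\la+\eta}\text{ have the same class for all }\eta\in Q .
\end{equation}

\begin{prop}\label{zhuL}
Every ideal of $\mc A$ is idempotent, and the image of $Z(\fl_\oa)$ in $\mc A$ is finite dimensional. For a class $o$, let $1_o$ be the idempotent of this image that corresponds to the characters of class $o$. Then $\Omega\,1_o=\epsilon(o)1_o$ for a scalar $\epsilon(o)$.
\end{prop}
\begin{proof}
Choose $\sA$ with $p\in\overline\sA$. Let $\mc A'$ be a quotient of $\mc A$, and let $P$ be as in (H2) for $\mf k=\fl_\oa$. The module $\mc A'\otimes_{U(\fl_\oa)}P$ is the top of an $L$-module in $\mc O_\sA$. By Proposition \ref{catO}, it is a direct sum of tops of modules $S_\sA(\Sigma)$. By (H2), $\mc A'$ acts faithfully on a finite direct sum of such tops.

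In particular, $\mc A'$ has no nilpotent ideals. Taking $\mc A'=\mc A/J^2$ shows that $J=J^2$ for every ideal $J$.

Now take $\mc A'=\mc A$. The top of $S_\sA(\Sigma)$ has finite length over $\fl_\oa$. All its central characters have class $W_p\Sigma$, by \eqref{class}. By Lemma \ref{energy}, $\Omega$ acts on it by a scalar that depends only on this class.
\end{proof}

\subsection{The Zhu algebra of $\mc B$}
We apply the functor $\dagger$ with $\mf k=\fl_\fa$. In the Ramond sector, the next lemma is a variant of a theorem of Arakawa \cite{Ar15b}, and we follow his argument.

\begin{lem}\label{commute}
\begin{enumerate}
\item For a Weyl $\widehat\fa$-module $V(E)$, we have $\Zhu(H(V(E)))\cong(E\otimes U(\fl_\fa))_\dagger$, as bimodules over the Zhu algebra of the $W$-algebra of $\fa$.
\item We have $\Zhu(\mc B)\cong\mc A_\dagger$. The conformal vector of $\mc B$ corresponds to $\Omega+c_0$ for a constant $c_0$.
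\end{enumerate}
\end{lem}
\begin{proof}
Let $M\in\KL$. The Zhu bimodule of the complex $C_\fa(M)$ is the tensor product of $\Zhu(M)$ with the Zhu algebras of the ghosts and of $\Phi_\oa$. This is the finite BRST complex that computes $\Zhu(M)_\dagger$; see \cite{DSK}. We obtain a natural map $\pi_M:\Zhu(H(M))\to\Zhu(M)_\dagger$.

Let $M=V(E)$, so that $\Zhu(M)=E\otimes U(\fl_\fa)$. Filter the source of $\pi_M$ by weight, and the target by the Kazhdan filtration. Modulo lower terms, the defining relations of $\Zhu$ kill the derivatives of generators and the non-integral generators. So by (R1) the associated graded of the source is a quotient of $S(\fl_\fa^f)\otimes E$. That of the target is $S(\fl_\fa^f)\otimes E$ by \cite{Gi}. The composite is the identity, since each generator has the corresponding element of $\fa^f$ or $E$ as its leading term. Both filtrations are bounded below, so $\pi_M$ is bijective. This proves (1).

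Both functors are right exact and commute with direct limits. So surjectivity of $\pi_M$ passes to quotients, extensions and unions. It therefore holds for all $M\in\KL$.

Now regard $V^k(\g)$ as an algebra. By Lemma \ref{pbw}, the same comparison of graded spaces applies, with $S(\fl_\fa^f\oplus(\fl\cap\mf m))$ on both sides. It shows that $\Zhu(H(V^k(\g)))\to U(\fl)_\dagger$ is an isomorphism of algebras.

Let $\mc I$ be the maximal ideal of $V^k(\g)$, and let $I\subset U(\fl)$ be its image. Since $\pi_{\mc I}$ is surjective, the image of $H(\mc I)$ in $U(\fl)_\dagger$ is $I_\dagger$. By exactness, $\Zhu(\mc B)=U(\fl)_\dagger/I_\dagger=\mc A_\dagger$. Finally, the conformal vectors of the ghosts and of $\Phi_\oa$ are scalars in their Zhu algebras.
\end{proof}

\begin{prop}\label{ss}
In both sectors, $\Zhu(\mc B)$ is finite dimensional and semisimple.
\end{prop}
\begin{proof}
It is finite dimensional by Lemma \ref{pbw}. By Lemma \ref{lattice}, $\mf z$ acts on $\mc A$ through a finite-dimensional algebra. So $\mc A$ is a finitely generated Harish-Chandra bimodule over $\fl_\fa$.

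The radical $\mc R$ of $\mc A_\dagger$ is stable under all automorphisms. By (H3), $\mc R=X_\dagger$ for a sub-bimodule $X\subset\mc A$. The ideal $J=\mc AX\mc A$ satisfies $J_\dagger=\mc R$, since $\dagger$ is exact and monoidal. From $J=J^2$ we get $\mc R=\mc R^2$, whence $\mc R=0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The algebra $R_L$ is generated by $\g$. By Proposition \ref{evensub}, (A3) and Lemma \ref{lattice}, we have $X_L\subset\overline\OO$.

Conversely, $\mc B$ is non-zero and its weights are bounded below. So its Neveu--Schwarz Zhu algebra $\mc A_\dagger$ is non-zero. By (H3), $f$ lies in the associated variety of $\mc A$. That variety is contained in $X_L$, because $\gr\mc A$ is a quotient of $R_L$. As $X_L$ is closed and stable under the adjoint group of $\fa$, it contains $\overline\OO$.
\end{proof}

\section{Block decomposition and rationality}\label{s6}

Fix a sector, and let $M$ be a positive energy $\mc B$-module. Since $\mc W$ is rational and $\mf z$ acts semisimply, we can write $M=\bigoplus_jM_j$. Here each $M_j$ is a graded simple $\mc W$-module on which the zero mode of $\mf z$ acts by a scalar.

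The center $Z(\fl_\fa)$ maps to the center of $\Zhu(\mc W)$. So $Z(\fl_\oa)$ acts on the top $M_j(0)$ by a character. Let $M[o]$ be the sum of those $M_j$ for which this character has class $o$. The following is the affine counterpart of the block decomposition in \cite[\S3.3]{CC}.

\begin{prop}\label{blocks}
Each $M[o]$ is a $\mc B$-submodule. The operator $L_0$ acts on the singular vectors of every subquotient of $M[o]$ by the scalar $\epsilon(o)+c_0$.
\end{prop}
\begin{proof}
By (A2), $L$ is a direct sum of simple $\widehat\fa$-modules $Y$, each homogeneous for the degree and for $\mf z$. Each $Y$ is a quotient of a Weyl module $V(E)$, where the $\h$-weights of $E$ lie in $Q$. Accordingly $\mc B=\bigoplus H(Y)$.

Suppose that some mode of $H(Y)$ has a non-zero component $M_1\to M_2$. For homogeneous $y\in H(Y)$, exactly one mode of $y$ can map $M_1(0)$ to $M_2(0)$. By the Jacobi identity with $\mc W$, these modes define a homomorphism of $\Zhu(\mc W)$-modules
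\[
\Zhu(H(Y))\otimes_{\Zhu(\mc W)}M_1(0)\longrightarrow M_2(0),
\]
as in \cite{FZ}. This homomorphism is non-zero. Indeed, $M_1$ is generated by its top, every non-zero vector of $M_2$ can be moved to its top, and commutators of modes of $\mc W$ with modes of $H(Y)$ are again modes of $H(Y)$.

By Lemma \ref{commute}(1), $\Zhu(H(Y))$ is a quotient of $(E\otimes U(\fl_\fa))_\dagger$. The functor $\dagger$ is exact and linear over both actions of the center. Let $\chi_\la$ be the character of $M_1(0)$. By (H1), the character of $M_2(0)$ is $\chi_{\la+\eta}$ for some $\h$-weight $\eta$ of $E$. By \eqref{class}, the two characters have the same class. So $M[o]$ is $\mc B$-stable.

A subquotient of $M[o]$ is a direct sum of simple $\mc W$-modules of class $o$, and its singular vectors lie in their tops. So $1_o$ acts on these vectors as the identity. Now apply Proposition \ref{zhuL} and Lemma \ref{commute}(2).
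\end{proof}

\begin{prop}\label{Brat}
The vertex superalgebra $\mc B$ is rational.
\end{prop}
\begin{proof}
We may assume that $M=M[o]$. Put $\epsilon=\epsilon(o)+c_0$. By Proposition \ref{ss}, the singular vectors of $M$ form a semisimple $\Zhu(\mc B)$-module. Each simple summand generates a simple $\mc B$-module, since a non-zero proper submodule would have a singular vector of weight greater than $\epsilon$. So the submodule $M'$ generated by the singular vectors is semisimple, and its weights lie in $\epsilon+\frac12\Z_{\ge0}$.

If $M'\ne M$, choose a non-zero singular vector of $M/M'$. It has weight $\epsilon$, so it has a lift $v$ with $(L_0-\epsilon)^2v=0$. A weight-lowering mode sends $v$ to a vector of $M'$ of generalized weight less than $\epsilon$, and hence to zero. Thus $v$ is singular and $v\in M'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Put $W=H_\g(L)$. By Theorem A, $W\otimes\mc F\cong\mc B\otimes\Phi_\ob$ as graded vertex superalgebras. By Lemma \ref{pbw}, $W$ is non-zero and lisse.

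In each sector, a positive energy module over $\mc B\otimes\Phi_\ob$ is the tensor product of a Fock space with a $\mc B$-module. The latter may carry the action of one further Clifford generator. By Proposition \ref{Brat} and averaging over that generator, $\mc B\otimes\Phi_\ob$ is rational.

Let $M$ be a positive energy $W$-module, and let $\mc F'$ be the Fock module of $\mc F$ in the same sector. Then $M\otimes\mc F'$ is a positive energy module over $W\otimes\mc F$, so it is semisimple. Its submodules are exactly the $M'\otimes\mc F'$, for submodules $M'\subset M$. Hence $M$ is semisimple, and $W$ is rational.

In particular, $W$ is a semisimple module over itself. As a quotient of $W^k(\g,f)$, its weight zero space is spanned by the vacuum. Hence $W$ is simple, and $W=W_k(\g,f)$.
\end{proof}

\appendix
\section{Simplicity of the reduction for the even part}\label{app}

The rationality theorem of \cite{McR} is used above for $H(L_{k_i}(\fa_i))$ itself, so we need this algebra to be simple. This is an instance of a conjecture of \cite{KRW,KW08}. For our levels it is known when $f$ has an even good grading \cite{AvE}. That excludes some of the orbits $\OO_i$ in type $C$, so we give a proof. In this appendix $\fa$ is a simple Lie algebra, with the usual normalization of the level.

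\begin{prop}\label{simple}
For every level $\ell$, the algebra $H(L_\ell(\fa))$ is zero or simple.
\end{prop}

Write $V=V^\ell(\fa)$ and $W^\ell=H(V)$. Let $V^\vee$ be the contragredient module \cite{FHL}, and put $X^\ell=H(V^\vee)$. The operators $L_{-1},L_0,L_1$ act on $V$ and $V^\vee$ at every level. On the complexes we replace $L_m$ by $L_m-(m+1)x_{(m)}$ plus the ghost and neutral terms. These operators commute with $\mathsf d$, and $L_0$ is then the weight.

\begin{lem}\label{A1}
We have $\dim X^\ell_n=\dim W^\ell_n$ for all $n$, and $L_1X^\ell_1=0$.
\end{lem}
\begin{proof}
The graded pieces of $V$ and $V^\vee$ are isomorphic as $\operatorname{Aut}(\fa)$-modules. So $V$ and $V^\vee$ have the same equivariant graded composition factors, with the same multiplicities.

Take $x$ dominant. A factor with top of highest weight $\mu$ in degree $m$ satisfies $(\mu|\mu+2\rho)=2(\ell+h^\vee)m$. By (R1) and (R2), its reduction has weights at least $m-\mu(x)$. So only finitely many factors contribute to a given weight. By exactness, $X^\ell_n\cong W^\ell_n$ as modules over the centralizer $\Gamma$ of the triple in $\operatorname{Aut}(\fa)$.

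In particular, $X^\ell_0$ is trivial and $X_1^\ell$ is the centralizer $\fa^\natural$ of the triple in $\fa$. It suffices to show that $\fa^\natural$ has no $\Gamma$-invariants. Any invariants lie in a Cartan subalgebra $\mf t$ of $\fa^\natural$. Take an involution of $\fa$ that equals $-1$ on a Cartan subalgebra containing $\mf t$ and $x$. It preserves the centralizer of $\mf t$, and it sends our triple to one with neutral element $-2x$. These two triples are conjugate inside the centralizer of $\mf t$. Hence some element of $\Gamma$ acts on $\mf t$ by $-1$.
\end{proof}

Fix a non-zero functional $\phi_\ell$ on $X^\ell$ supported in weight zero. For $w\in W^\ell_n$ and $v\in X^\ell_n$, put $\langle w,v\rangle=\phi_\ell(Y(e^{L_1}w,1)v)$.

\begin{lem}\label{A2}
This pairing is perfect for all $\ell$ and $n$.
\end{lem}
\begin{proof}
\emph{Step 1.} Let $\operatorname{Re}(\ell'+h^\vee)<0$. The Casimir relation above shows that $V^{\ell'}(\fa)$ is simple. So $X^{\ell'}=W^{\ell'}$, and the pairing is the invariant form, up to a scalar in each weight. Its determinant in a given weight is a polynomial in $\ell'$. It is non-zero because $W^{\ell'}$ is simple for generic $\ell'$ \cite[\S3]{CL1}.

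Let $\mc F$ be the $bc$-system on an even number of copies of the adjoint representation. It carries $\fa$-currents of some level $c>0$. With enough copies, the pairing at $\ell'=\ell-c$ is perfect in all weights $\le n$.

\emph{Step 2.} The algebra $\mc F$ has a unique simple module. So it is self-contragredient, both for the degree and for the weight. Grade it by weight. Since $\ker L_{-1}$ is spanned by the vacuum, $\mc F/L_1\mc F$ is one dimensional. It lies in weight $0$ and in a single charge. Let $\phi_{\mc F}$ be the corresponding functional. For $y\in\mc F_m$ and $y'\in\mc F_{m'}$, the number $\phi_{\mc F}(Y(e^{L_1}y,1)y')$ is the invariant form on $(e^{L_{-1}}y,y')$, up to a phase. Thus it vanishes for $m'<m$ and gives a perfect pairing for $m'=m$.

We claim that every weight zero functional on $X^{\ell'}\otimes\mc F$ killing the image of $L_1$ is a multiple of $\phi_{\ell'}\otimes\phi_{\mc F}$. Indeed, let $v\in X^{\ell'}_m$ and $y\in\mc F_{-m}$ with $m>0$. Then $y=L_1y'$ for some $y'$, so $v\otimes y\equiv-L_1v\otimes y'$ modulo the image of $L_1$. By induction, the functional is determined by its values on $X_0^{\ell'}\otimes(\mc F_0/L_1\mc F_1)$. By Lemma \ref{A1}, $\phi_{\ell'}\otimes\phi_{\mc F}$ is such a functional. This proves the claim.

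\emph{Step 3.} The diagonal map $\iota:V\to V^{\ell'}(\fa)\otimes\mc F$ is injective. So its transpose $\iota^\vee:V^{\ell'}(\fa)^\vee\otimes\mc F\to V^\vee$ is surjective. By (R2), $\psi=\phi_\ell\circ H(\iota^\vee)$ is non-zero. It kills the image of $L_1$ by Lemma \ref{A1}.

By Lemma \ref{transl}, the $\mc F$-charge defines a decreasing filtration on $H(V^{\ell'}(\fa)^\vee\otimes\mc F)$ with associated graded $X^{\ell'}\otimes\mc F$. The filtration is finite in each weight, and it is compatible with $L_1$ and with products. Let $q_0$ be the last step on which $\psi$ is non-zero. By Step 2, $\psi$ induces a non-zero multiple of $\phi_{\ell'}\otimes\phi_{\mc F}$ on the graded piece of charge $q_0$.

\emph{Step 4.} Represent $0\ne w\in W_n^\ell$ by a cocycle in $C_-$. Then $\iota(w)$ lies in $C_-\otimes\mc F$ and involves only $\mc F$-charges $\le0$. Its component $\bar w$ of lowest $\mc F$-charge $q$ is a non-zero element of $W^{\ell'}\otimes\mc F$. Vectors of $\mc F$ of charge $\le0$ have weight $\ge0$. So $\bar w=\sum_{m\le n}\bar w_m$ with $\bar w_m\in W_m^{\ell'}\otimes\mc F_{n-m}$.

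Let $m$ be maximal with $\bar w_m\ne0$. By Steps 1 and 2, some $\bar v\in X_m^{\ell'}\otimes\mc F_{n-m}$ of $\mc F$-charge $q_0-q$ pairs non-trivially with $\bar w_m$. By Step 2, it pairs to zero with the other components of $\bar w$. If $v$ is a lift of $\bar v$, then Step 3 gives $\langle w,H(\iota^\vee)v\rangle\ne0$. The pairing is therefore perfect, by Lemma \ref{A1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{simple}]
The module $L_\ell(\fa)$ is the image of a map $V\to V^\vee$. By (R2), $H(L_\ell(\fa))$ is both a quotient of $W^\ell$ and a submodule of $X^\ell$. By Lemma \ref{A2}, every non-zero graded submodule of $X^\ell$ contains the line $X_0^\ell$. So every non-zero graded ideal of $H(L_\ell(\fa))$ contains the vacuum.
\end{proof}

\end{document}
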